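\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newenvironment{pf}{\noindent{\bf Proof:}\\}{\begin{flushright}///\end{flushright}}

\begin{document}

\begin{center}
{\LARGE\bf A Willmore inequality under fixed conformal class\\[.15cm]
in any genus and codimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\bf Abstract:}
We bound the Willmore energy of conformal immersions of a closed Riemann
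surface into $\R^n$ from below in terms of a harmonic map to the circle.
If this map has connected regular fibres and Dirichlet energy at most one,
the bound is $2\pi^2$, and only the Clifford torus attains it. This extends
the Willmore inequality in arbitrary codimension from tori to explicit
families, and to open sets, of conformal classes of every genus.
\end{quote}

\section{Introduction}

Let $f:\Sigma\to\R^n$ be a smooth immersion of a closed connected surface of
genus $p$, with induced metric $g$ and mean curvature vector
$\vec{\mathbf H}=\Delta_g f$. Its Willmore energy
\[
 \W(f)=\frac14\int_\Sigma|\vec{\mathbf H}|^2\,d\mu_g
\]
is M\"obius invariant. By the Gau\ss--Bonnet theorem, it is related to the
second fundamental form $A$ by
\begin{equation}\label{gauss}
 \int_\Sigma|A|^2\,d\mu_g=4\W(f)+8\pi(p-1).
\end{equation}
For a Riemann surface $\Sigma$, let $\M_n(\Sigma)$ be the infimum of $\W$ over
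its conformal immersions into $\R^n$. Kuwert and Sch\"atzle \cite{KS} showed for
$n=3,4$ that this infimum is attained when it lies below a certain threshold.
Kuwert--Li \cite{KL} and Rivi\`ere \cite{Ri} extended this to all $n$, with
threshold $8\pi$.

The basic lower bound is that of Li and Yau \cite{LY},
\begin{equation}\label{liyau}
 \M_n(\Sigma)\ge\tfrac12\,\lambda_1(g_0)\,\mu_{g_0}(\Sigma)
 \quad\mbox{for every conformal metric }g_0 .
\end{equation}
For tori it was refined by Montiel--Ros \cite{MR} and Bryant \cite{Br}. These
bounds see only the area of the surface in $S^n$, and they deteriorate when
a handle becomes long.

One expects $\W(f)\ge2\pi^2$ for all $p\ge1$ and all $n$. Marques and Neves
\cite{MN} proved this for $n=3$. Ni and Wang \cite{NW} recently proved it for
$p=1$ and all $n$. They estimate the energy of the Gau\ss\ map by
(\ref{gauss}), and so rely on the vanishing of the last term. For $p\ge2$ and
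$n\ge4$ the inequality is known for large genus, because the infimum of $\W$
tends to $8\pi$ as $p\to\infty$, see \cite{KLS}. For minimal surfaces
in spheres see \cite{WX}.

Here we prove an estimate which detects long handles and does not use
(\ref{gauss}). Let $y:\Sigma\to\R/\Z$ be a non-constant harmonic map and put
$E:=\int_\Sigma|dy|^2d\mu_g$. With a local harmonic conjugate $x$ of $y$, the
metric $g_0:=dx^2+dy^2$ is conformal, flat with cone points, and has area $E$.
We denote by $\lambda_\theta$ the Poincar\'e constant of the form
$\theta|\partial_xh|^2+(1-\theta)|\partial_yh|^2$ on functions which have mean
zero on the fibres of $y$ and may be twisted by a phase $e^{iay}$, see
Definition \ref{def}.

\medskip\noindent{\bf Theorem \ref{main}}
{\it Every conformal immersion $f:\Sigma\to\R^n$ satisfies}
\[
 \W(f)\ge E\,\min\Big(\frac{\pi^2}{\theta},\,\lambda_\theta\Big)
 \qquad\mbox{\it for all }0<\theta\le\tfrac12 .
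\]

Since $e^{2\pi iy}$ is an eigenfunction of $g_0$, the bound (\ref{liyau}) for
this metric is at most $2\pi^2E$. The theorem multiplies the contribution of
this eigenfunction by $1/(2\theta)$. That is exactly the gain needed for the
following sharp statement.

\medskip\noindent{\bf Theorem \ref{conn}}
{\it If $E\le1$ and the regular fibres of $y$ are connected, then every
conformal immersion $f:\Sigma\to\R^n$ satisfies $\W(f)\ge2\pi^2$. Equality
holds only if $f$ parametrizes a M\"obius image of the Clifford torus.}

\medskip
The hypothesis holds whenever $\Sigma$ is obtained from a cylinder
$\R/\Z\times[0,b]$, $b\ge1$, by gluing the top to the bottom with an interval
exchange. Every genus $p\ge1$ occurs in this way. For $p\ge2$, the
inequality $\inf_n\M_n>2\pi^2$ holds on an open subset of Teichm\"uller space
containing all surfaces of Theorem \ref{conn}, see Corollary \ref{open}.
For $p=1$, the theorem covers the tori $\C/(\Z+\tau\Z)$ with
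$\mathrm{Im}\,\tau\ge1$, and (\ref{liyau}) covers the remaining ones. So we also
obtain a short new proof of the Willmore conjecture for tori in every
codimension. We do not prove $\W\ge2\pi^2$ for all conformal classes of genus
$p\ge2$. That problem remains open.

The proof replaces the single M\"obius transformation in the balancing argument
of Hersch \cite{He} and Li--Yau by a loop of them, one for each fibre of $y$.
This loop is a closed curve in hyperbolic space, and we find it by the direct
method. Several ingredients have predecessors. Averaging the immersion over
parallel circles is taken from \cite{NW}. Using conformality to shift energy
between two directions goes back to \cite{MR}. Closed hyperbolic curves appear
for tori of revolution in Langer--Singer \cite{LS}. Proposition \ref{gauge} is
an inequality version of the description of $\W$ by maps into pairs of points,
as in H\'elein \cite{Hel} and Ma \cite{Ma}.

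\section{The energy in a moving gauge}

We compose $f$ with an inverse stereographic projection and obtain
$F:\Sigma\to S^n\subseteq\R^{n+1}$ with $\W(F)=\W(f)$. From now on $g$ is the
metric induced by $F$. Let $\la\cdot,\cdot\ra$ be the Minkowski product on
$\R\times\R^{n+1}$ and put
\[
 X:=(1,F),\qquad \Hy:=\{q\ |\ \la q,q\ra=-1,\ q_0>0\}.
\]
For a $C^1$-map $q:\Sigma\to\Hy$ into hyperbolic space we define
\begin{equation}\label{phi}
 \varphi:=\frac{X}{-\la X,q\ra}-q .
\end{equation}
This is the unit vector in $T_q\Hy$ pointing to $F\in S^n=\partial\Hy$. For
constant $q$ it is a M\"obius image of $F$. We write $D$ for the covariant
derivative in $q^*T\Hy$ and $v^\perp:=v-\la v,\varphi\ra\varphi$.

\begin{proposition}\label{gauge}
The linear map $D\varphi+dq^\perp$ is conformal and injective at every point, and
\begin{equation}\label{gauge.est}
 \W(f)\ge\frac12\int_\Sigma\Big(|D\varphi|^2-|dq^\perp|^2\Big)\,d\mu_g .
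\end{equation}
\end{proposition}
\begin{pf}
We have
\[
 \W(f)=\frac14\int_\Sigma\la\Delta_gX,\Delta_gX\ra\,d\mu_g,\qquad
 \la\Delta_gX,X\ra=-2,\qquad\la\Delta_gX,dX\ra=0 .
\]
Let $Y$ be any $C^1$-field with $\la Y,Y\ra=0$ and $\la X,Y\ra=-1$, and put
$\alpha:=\la Y,dX\ra$. Then $Z:=\Delta_gX-2Y$ lies in $X^\perp$. On $X^\perp$ the
Minkowski product is positive semidefinite, and $dX$ maps $T\Sigma$
isometrically into it. Bessel's inequality gives
\[
 \la\Delta_gX,\Delta_gX\ra-4\la\Delta_gX,Y\ra=\la Z,Z\ra
 \ge|\la Z,dX\ra|^2=4|\alpha|^2 .
\]
Integrating by parts, we get
\begin{equation}\label{pair}
 \W(f)\ge\int_\Sigma\Big(|\alpha|^2-\la dX,dY\ra\Big)\,d\mu_g ,
\end{equation}
where $\la dX,dY\ra$ is traced with $g$. If we replace $(X,Y)$ by
$(e^uX,e^{-u}Y)$, then $\alpha$ becomes $\alpha-du$ and $\la dX,dY\ra$ becomes
$\la dX,dY\ra-2g(\alpha,du)+|du|^2$. Hence the integrand in (\ref{pair}) does not
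change, and we may evaluate it on the pair
\[
 \hat X=q+\varphi,\qquad\hat Y=\tfrac12(q-\varphi).
\]
With $\beta:=\la\varphi,dq\ra$ we have $d\varphi=D\varphi+\beta q$, so
\[
 \la\hat Y,d\hat X\ra=-\beta,\qquad
 \la d\hat X,d\hat Y\ra=\tfrac12\big(|dq|^2-|D\varphi|^2+|\beta|^2\big).
\]
As $|dq^\perp|^2=|dq|^2-|\beta|^2$, this is (\ref{gauge.est}). Finally
$d\hat X=D\varphi+dq^\perp+\beta\hat X$. Thus $D\varphi+dq^\perp$ induces the same
metric as $\hat X$, which is $\la X,q\ra^{-2}g$.
\end{pf}

\section{Direct method}

We fix a non-constant harmonic map $y:\Sigma\to\R/\Z$. Away from its finitely
many critical points, $x+iy$ is a local holomorphic coordinate. We put
$\mu_0:=|dy|^2\mu_g=dx\,dy$. By the divergence theorem, all regular fibres
$y^{-1}(t)$ have the same $g_0$-length, and by the co-area formula this length
is $E$. Integrals and $L^2$-norms in the variable $t$ are taken over $\R/\Z$.

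For a closed $C^1$-curve $\gamma:\R/\Z\to\Hy$ we define $\varphi$ by (\ref{phi})
with $q=\gamma\circ y$. On the fibre $y^{-1}(t)$ it takes values in the fixed
vector space $T_{\gamma(t)}\Hy$, so we can put
\begin{equation}\label{mean}
 U(t):=\frac1E\int_{y^{-1}(t)}\varphi\,dx,\qquad \xi:=\varphi-U\circ y .
\end{equation}
For a $C^1$-field $\psi$ along $\gamma$, harmonicity of $y$ gives
\[
 \int_\Sigma\partial_y\la\varphi,\psi\circ y\ra\,d\mu_0
 =\int_\Sigma g\big(d\la\varphi,\psi\circ y\ra,dy\big)\,d\mu_g=0 .
\]
Hence $U\in W^{1,2}$, and its covariant derivative $DU$ is the fibre mean of
$D_y\varphi$. Therefore
\begin{equation}\label{split}
\begin{split}
 E&=E\,\|U\|^2+\int_\Sigma|\xi|^2\,d\mu_0,\\
 \int_\Sigma|D_y\varphi|^2\,d\mu_0&=E\,\|DU\|^2+\int_\Sigma|D_y\xi|^2\,d\mu_0 .
\end{split}
\end{equation}
The next proposition selects $\gamma$. Its first part is Hersch's lemma, in the
form given by the conformal barycenter of Douady and Earle \cite{DE}.

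\begin{proposition}\label{direct}
There is a constant curve $\gamma$ with $\int U\,dt=0$. For every $\kappa>0$
there is a closed curve $\gamma\in W^{2,\infty}(\R/\Z,\Hy)$ with
\begin{equation}\label{euler}
 D\gamma'=-\kappa\,U .
\end{equation}
\end{proposition}
\begin{pf}
For $z\in\Sigma$, the function $B_z(q):=\log(-\la X(z),q\ra)$ on $\Hy$ has
gradient $-\varphi$. In particular it is $1$-Lipschitz. We claim that
\[
 B(q):=\frac1E\int_\Sigma B_z(q)\,d\mu_0(z)\to\infty\quad\mbox{as }q\to\infty .
\]
Indeed, for $q=(\cosh r,v\sinh r)$ with $v\in S^n$ and $r\ge0$,
\[
 -\la X,q\ra\ge\max\big(e^{-r},\tfrac12e^r(1-F\cdot v)\big).
\]
Since $F_*\mu_0$ has no atoms, there is $\delta>0$ with
$\mu_0(\{1-F\cdot v<\delta\})\le E/4$ for all $v$. For large $r$ we get
$B(q)\ge\frac34(r+\log\frac\delta2)-\frac r4$, and the claim follows. A minimum
point of $B$ is the desired constant curve.

Next we consider
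\[
 \mathcal J(\gamma):=\frac12\|\gamma'\|^2
 +\frac\kappa E\int_\Sigma B_z\big(\gamma(y(z))\big)\,d\mu_0(z)
\]
on closed $W^{1,2}$-curves. By the Lipschitz bound,
\[
 \mathcal J(\gamma)\ge\tfrac12\|\gamma'\|^2-\kappa\|\gamma'\|+\kappa B(\gamma(0)).
\]
So a minimizing sequence has bounded energy and stays in a compact set. A
subsequence converges uniformly and weakly in $W^{1,2}$ to a minimizer. Its
Euler--Lagrange equation is (\ref{euler}), and $|U|\le1$ gives
$\gamma\in W^{2,\infty}$.
\end{pf}

\section{The general inequality}

For $\xi$ as in (\ref{mean}) we put
\[
 Q_\theta(\xi):=\int_\Sigma
 \Big(\theta\,|\partial_x\xi|^2+(1-\theta)\,|D_y\xi|^2\Big)\,d\mu_0 .
\]

\begin{lemma}\label{key}
Let $f:\Sigma\to\R^n$ be a conformal immersion and $0<\theta\le\frac12$. Then
there is a closed $C^1$-curve $\gamma$ such that
\begin{equation}\label{key.est}
 \W(f)\ge Q_\theta(\xi)+\frac{\pi^2}{\theta}\,E\,\|U\|^2 .
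\end{equation}
\end{lemma}
\begin{pf}
For any $\gamma$ we have $dq=\gamma'\,dy$, and the conformality in Proposition
\ref{gauge} gives
\begin{equation}\label{conf}
 |\partial_x\varphi|^2=|D_y\varphi+\gamma'^\perp|^2>0
\end{equation}
away from the critical points of $y$. The integral in (\ref{gauge.est}) is
conformally invariant, so we may compute it with $g_0$. We add to its integrand
the vanishing term
$(\frac12-\theta)(|D_y\varphi+\gamma'^\perp|^2-|\partial_x\varphi|^2)$.
As $D_y\varphi\perp\varphi$, we obtain
\[
 \W(f)\ge\int_\Sigma\Big(\theta|\partial_x\varphi|^2+(1-\theta)|D_y\varphi|^2
 +(1-2\theta)\la D_y\varphi,\gamma'\ra-\theta|\gamma'^\perp|^2\Big)d\mu_0 .
\]
By $|\gamma'^\perp|\le|\gamma'|$ and (\ref{split}),
\begin{equation}\label{key.1}
 \W(f)\ge Q_\theta(\xi)+E\Big((1-\theta)\|DU\|^2
 +(1-2\theta)\int\la DU,\gamma'\ra\,dt-\theta\|\gamma'\|^2\Big).
\end{equation}
If $\theta=\frac12$, we take the constant curve of Proposition \ref{direct}, and
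(\ref{key.est}) follows from Wirtinger's inequality $\|DU\|\ge2\pi\|U\|$.

If $\theta<\frac12$, we take a solution of (\ref{euler}) with
\[
 \kappa:=2\pi^2(1-2\theta)/\theta .
\]
We claim
\begin{equation}\label{three}
 \int\la DU,\gamma'\ra\,dt=\kappa\|U\|^2,\qquad
 \|\gamma'\|\le\frac{\kappa}{2\pi}\|U\|,\qquad
 \|DU\|\ge2\pi\|U\| .
\end{equation}
The identity follows from (\ref{euler}) by integration by parts. The first
inequality is Proposition \ref{wirt} of the appendix. The second follows from
these two by the Cauchy--Schwarz inequality. Thus the bracket in (\ref{key.1})
is at least
\[
 \Big(4\pi^2(1-\theta)+(1-2\theta)\kappa-\frac{\theta\kappa^2}{4\pi^2}\Big)\|U\|^2
 =4\pi^2\Big(1-\theta+\frac{(1-2\theta)^2}{4\theta}\Big)\|U\|^2
 =\frac{\pi^2}\theta\|U\|^2 .
\]
\end{pf}

\begin{definition}\label{def}
For $0<\theta\le\frac12$ we put
\[
 \lambda_\theta:=\inf\int_\Sigma
 \Big(\theta\,|\partial_xh|^2+(1-\theta)\,|\partial_yh+iah|^2\Big)\,d\mu_0 .
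\]
The infimum is taken over all $a\in\R$ and all $h\in W^{1,2}(\Sigma,\C)$ with
\[
 \int_\Sigma|h|^2\,d\mu_0=1,\qquad
 \int_\Sigma h\,(\chi\circ y)\,d\mu_0=0\quad\mbox{for all }\chi\in C^0(\R/\Z).
\]
\end{definition}
Multiplying $h$ by powers of $e^{2\pi iy}$, we see that it suffices to take
$0\le a\le2\pi$.

\begin{theorem}\label{main}
Let $\Sigma$ be a closed Riemann surface and $y:\Sigma\to\R/\Z$ a non-constant
harmonic map of energy $E$. Then every conformal immersion
$f:\Sigma\to\R^n$ satisfies
\[
 \W(f)\ge E\,\min\Big(\frac{\pi^2}{\theta},\,\lambda_\theta\Big)
 \qquad\mbox{for all }0<\theta\le\tfrac12 .
\]
\end{theorem}
\begin{pf}
We take $\gamma$ from Lemma \ref{key}. Its holonomy is orthogonal, so
$\gamma^*T\Hy\otimes\C$ has a periodic unitary frame $e_j$ with $De_j=ia_je_j$
for constants $a_j\in\R$. The components of $\xi$ in this frame have mean zero on
the fibres. Hence by (\ref{split})
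\[
 Q_\theta(\xi)\ge\lambda_\theta\int_\Sigma|\xi|^2\,d\mu_0
 =\lambda_\theta E\,(1-\|U\|^2).
\]
As $\|U\|\le1$, the assertion follows from (\ref{key.est}).
\end{pf}

\section{The case of connected fibres}

For a regular value $t$, let $w(t)E$ be the $g_0$-length of the longest
component of $y^{-1}(t)$. Thus $0<w\le1$, and $w(t)=1$ if and only if the fibre
is connected.

\begin{proposition}\label{weight}
If $E\le1$, then every conformal immersion $f:\Sigma\to\R^n$ satisfies
\[
 \W(f)\ge2\pi^2\int_0^1\big(2w(t)-1\big)_+^2\,dt .
\]
\end{proposition}
\begin{pf}
Lemma \ref{key} with $\theta=E/2$ reads
\begin{equation}\label{w.1}
 \W(f)\ge(1-\theta)\int_\Sigma|D_y\xi|^2\,d\mu_0
 +\int_0^1\Big(\frac E2\int_{y^{-1}(t)}|\partial_x\varphi|^2\,dx
 +2\pi^2|U|^2\Big)dt .
\end{equation}
Fix a regular value $t$, and let $u\in[0,1]$ be the norm of the mean of $\varphi$
over the longest component of the fibre. Wirtinger's inequality on this
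component and $|\varphi|=1$ give
\[
 \int_{y^{-1}(t)}|\partial_x\varphi|^2\,dx\ge\frac{4\pi^2}{wE}(1-u^2),
 \qquad |U|\ge wu-(1-w).
\]
So the last integrand in (\ref{w.1}) is at least
\[
 2\pi^2\Big(\frac{1-u^2}{w}+(wu-1+w)_+^2\Big).
\]
The derivative of the bracket in $u$ is at most $-2u/w+2w^2u\le0$. Hence the
bracket is at least its value $(2w-1)_+^2$ at $u=1$.
\end{pf}

\begin{theorem}\label{conn}
Let $\Sigma$ be a closed Riemann surface with a non-constant harmonic map
$y:\Sigma\to\R/\Z$ of energy $E\le1$ whose regular fibres are connected. Then
every conformal immersion $f:\Sigma\to\R^n$ satisfies
\[
 \W(f)\ge2\pi^2 .
\]
Equality holds only if $f$ parametrizes a M\"obius image of the Clifford torus.
\end{theorem}
\begin{pf}
The inequality is Proposition \ref{weight} with $w=1$. Suppose $\W(f)=2\pi^2$.
Then all estimates from (\ref{key.1}) onwards are equalities. In particular
$D_y\xi=0$ by (\ref{w.1}).

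First let $E<1$, so that $\theta<\frac12$. Equality in (\ref{three}) yields
$\|DU-4\pi^2\kappa^{-1}\gamma'\|=0$. By continuity,
\[
 D_y\varphi=4\pi^2\kappa^{-1}\gamma'
\]
at all non-critical points of $y$. Moreover equality holds in Proposition
\ref{wirt}, so $\gamma'(t_0)=0$ for some $t_0$. At a non-critical point of
$y^{-1}(t_0)$ we get $D_y\varphi+\gamma'^\perp=0$, which contradicts (\ref{conf}).

Hence $E=1$, the curve $\gamma$ is constant, and $\varphi:\Sigma\to S^n$ is a
M\"obius image of $F$. We have equality in Wirtinger's inequality both for $U$
and on the fibres, and $\partial_y\xi=0$. On each cylinder of regular fibres,
therefore,
\[
 \varphi=v_1\cos2\pi x+v_2\sin2\pi x+v_3\cos2\pi y+v_4\sin2\pi y
\]
with constant vectors $v_j$. As $\varphi$ is conformal and $|\varphi|=1$, the $v_j$
are orthogonal and of length $1/\sqrt2$. So $\varphi$ induces the metric
$2\pi^2g_0$. Since $\varphi$ is an immersion, $y$ has no critical points. Then
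$\varphi$ is a locally isometric covering of a Clifford torus, and it has one
sheet because its area is $2\pi^2$.
\end{pf}

\noindent{\bf Remarks:}\\
1. Take cylinders $\R/\Z\times[0,b_j]$, $j\in\Z/m\Z$, and glue the top of each to
the bottom of the next by an interval exchange. With $b:=\sum b_j$, the height
divided by $b$ is a harmonic map to $\R/\Z$. Its regular fibres are connected, and
$E=1/b$. So Theorem \ref{conn} applies if $b\ge1$. For instance, a gluing which
rearranges four arcs $ABCD$ as $CBAD$ creates two cone points of angle $4\pi$.
With $m=p-1$ such gluings we get a family of surfaces of genus $p$ with $5p-5$
real parameters.\\
2. So far we have used $\partial_x$ only up to sign. Theorems \ref{main} and
\ref{conn} therefore hold for non-orientable surfaces with a conformal structure
as well.

\section{Consequences for $\M_n$}

In genus $p\ge2$, Theorem \ref{main} leaves some room. This room allows us to
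perturb the conformal class, and thereby to give up connectedness of the fibres.

\begin{proposition}\label{strict}
If $\Sigma$ has genus $p\ge2$ and the regular fibres of $y$ are connected, then
$\lambda_\theta>4\pi^2\theta/E^2$.
\end{proposition}
\begin{pf}
Put $k:=2\pi/E$. Wirtinger's inequality on the fibres gives
$\lambda_\theta\ge\theta k^2$. By Rellich's theorem, the infimum in Definition
\ref{def} is attained by some pair $(h,a)$. If $\lambda_\theta=\theta k^2$, then
\[
 \partial_yh=-iah,\qquad\partial_x^2h=-k^2h .
\]
In particular $h$ is smooth on the connected set of non-critical points of $y$.
There the functions $h_\pm:=h\mp ik^{-1}\partial_xh$ satisfy
\[
 dh_\pm=i(\pm k\,dx-a\,dy)\,h_\pm .
\]
They have constant modulus, and at least one of them is not zero. For this
sign, $\omega:=(\pm k\,dx-a\,dy)/2\pi$ has integer periods. The map
$(\int\omega,y):\Sigma\to\R^2/\Z^2$ is locally a linear isomorphism applied to the
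holomorphic function $x+iy$, so it is a branched covering. Its degree is
$|\int_\Sigma\omega\wedge dy|=1$. Thus $\Sigma$ is a torus, a contradiction.
\end{pf}

\begin{corollary}\label{open}
Let $\Sigma$ have genus $p\ge2$ and satisfy the assumptions of Theorem
\ref{conn}. Then there are $\delta>0$ and a neighbourhood of $\Sigma$ in
Teichm\"uller space on which
\[
 \M_n\ge2\pi^2+\delta\qquad\mbox{for all }n\ge3 .
\]
\end{corollary}
\begin{pf}
For $\theta_0=E/2$, Proposition \ref{strict} gives $E\lambda_{\theta_0}>2\pi^2$.
Clearly $\lambda_\theta\ge(\theta/\theta_0)\lambda_{\theta_0}$ for $\theta<\theta_0$.
So we can fix $\theta<\theta_0$ with
$E\min(\pi^2/\theta,\lambda_\theta)>2\pi^2$. By Theorem \ref{main}, it remains to
show that this quantity is lower semicontinuous in the conformal structure.

Let $g_m\to g$ smoothly. The $g_m$-harmonic maps $y_m$ homotopic to $y$,
normalized at one point, converge smoothly to $y$. In particular their
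energies converge to $E$. The form in Definition \ref{def} equals
\begin{equation}\label{inv}
 \int_\Sigma\Big(\theta\,|\eta|^2+(1-2\theta)\,|g(\eta,\nu)|^2\Big)\,d\mu_g,
 \qquad\eta=dh+iah\,dy,\quad\nu=\frac{dy}{|dy|}.
\end{equation}
Let $(h_m,a_m)$ be admissible for $(g_m,y_m)$, with $0\le a_m\le2\pi$ and bounded
values of (\ref{inv}). Then $dh_m$ is bounded in $L^2$, and by the
normalization and Poincar\'e's inequality $h_m$ is bounded in $W^{1,2}$. For a
subsequence, $a_m\to a$, and $h_m\to h$ weakly in $W^{1,2}$ and strongly in $L^2$.
The limit is admissible for $(g,y)$. Since $\nu_m\to\nu$ boundedly and almost
everywhere, $\eta_m$ and $g_m(\eta_m,\nu_m)$ converge weakly in $L^2$ to $\eta$ and
$g(\eta,\nu)$. Hence (\ref{inv}) is lower semicontinuous along this sequence, and so is
$\lambda_\theta$.
\end{pf}

Finally, Theorem \ref{main} gives a Willmore inequality with multiplicity, which
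applies at arbitrarily high energy. Let $T=\C/\Lambda$ with $\Lambda=\Z+\tau\Z$ and
$b:=\mathrm{Im}\,\tau\ge1$. Let $\Sigma_1\to T$ be a holomorphic map of degree $d$
which is surjective on fundamental groups. Let $\Sigma_k\to T$ be its pull-back
under multiplication by $k$ on $T$. This is again a connected branched covering
of degree $d$.

\begin{corollary}\label{cover}
For all sufficiently large $k$ we have $\M_n(\Sigma_k)\ge2\pi^2d$ for every $n$.
\end{corollary}
\begin{pf}
Let $y$ be the pull-back of $\mathrm{Im}\,z/b$ to $\Sigma_k$. Then $E=d/b$, and we
take $\theta=1/(2b)$. By Theorem \ref{main} it suffices to show
$\lambda_\theta\ge2\pi^2b$. We split an admissible $h$ as $h_0+h_1$, where $h_0$ is
pulled back from $T$ and $h_1$ has sum zero over the sheets. The splitting is
orthogonal both in $L^2(\mu_0)$ and for the form in Definition \ref{def}. The
horizontal circles of $T$ have $g_0$-length $1/b$, and $h_0$ has mean zero on
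them. So the Rayleigh quotient of $h_0$ is at least $4\pi^2b^2\theta=2\pi^2b$.

To treat $h_1$, let $\tilde\Sigma\to\C$ be the pull-back of $\Sigma_1$ to the
universal covering of $T$. It is connected, and
$\Sigma_k=\tilde\Sigma/k\Lambda$. Fix a large disc in $\C$ which contains a
fundamental domain of $\Lambda$ and has a connected preimage with smooth
boundary. On this preimage $e^{iay}h_1$ has mean zero, so Poincar\'e's
inequality applies to it. The $k^2$ translates of the preimage by
$\Lambda/k\Lambda$ cover $\Sigma_k$ with multiplicity bounded independently of $k$,
and $g_0$ is $(kb)^{-2}$ times the metric lifted from $\C$. Summing over the
translates, we get
\[
 \int_{\Sigma_k}|h_1|^2\,d\mu_0
 \le\frac C{k^2}\int_{\Sigma_k}|dh_1+iah_1\,dy|_{g_0}^2\,d\mu_0
\]
with $C$ independent of $k$ and $a$. So the Rayleigh quotient of $h_1$ is at
least $\theta k^2/C$, which exceeds $2\pi^2b$ for large $k$.
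\end{pf}

For $\tau=i$, the composition of $\Sigma_k\to T$ with the Clifford torus is a
branched conformal immersion of energy exactly $2\pi^2d$.

\bigskip\noindent{\LARGE\bf Appendix}
\appendix
\section{Closed curves in hyperbolic space}

Wirtinger's inequality is known to persist in non-positive curvature, see for
instance \cite{Gr}. We need the following form, together with its equality case.

\begin{proposition}\label{wirt}
Every closed curve $\gamma\in W^{2,2}(\R/\Z,\Hy)$ satisfies
\[
 2\pi\|\gamma'\|\le\|D\gamma'\| .
\]
If equality holds, then $\gamma'$ has a zero.
\end{proposition}
\begin{pf}
We may assume that $\gamma$ is not constant. Let $o\in\Hy$ minimize
$\int\mathrm{dist}(o,\gamma)^2dt$, and put $r:=\mathrm{dist}(o,\gamma)$. Then
$\exp_o^{-1}\gamma$ has mean zero. Since $\exp_o^{-1}$ is $1$-Lipschitz,
Wirtinger's inequality in $T_o\Hy$ gives $2\pi\|r\|\le\|\gamma'\|$.

The Hessian of $\frac12\mathrm{dist}(o,\cdot)^2$ has eigenvalue $1$ in the radial
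direction and $r\coth r\ge1$ in the others. Therefore
\[
 0=\int\big(\tfrac12r^2\big)''\,dt\ge\|\gamma'\|^2-\|r\|\,\|D\gamma'\|
 \ge\|\gamma'\|^2-\frac1{2\pi}\|\gamma'\|\,\|D\gamma'\| ,
\]
which is the inequality. If equality holds, then $\gamma'$ is radial wherever
$r>0$. At a maximum point of $r$ its radial part vanishes as well, so
$\gamma'=0$ there.
\end{pf}

\end{document}
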